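\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sph{\mathbb{S}}
\def\h{\mathfrak{h}}
\def\so{\mathfrak{so}}
\def\uu{\mathfrak{u}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Manifolds covered by a torus]
{Flat orbifolds, polyhedral metrics and manifolds covered by a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper the manifolds that occur as orbit spaces of
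crystallographic groups are determined up to homeomorphism and finite
covers: they are the products of a torus, spheres and complex
projective spaces. In the simply connected case no cover is needed,
and the factors are read off from the rotations in the group. The same
list is obtained for closed polyhedral manifolds of nonnegative
curvature. Applications are given to Latt\`es maps and to the torus
fibrations of Kummer constructions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a crystallographic group, that is, a discrete cocompact
group of isometries of $\R^n$, where $n\ge 2$. By Bieberbach's theorem
the orbit space $X=\R^n/\Gamma$ is the quotient of a flat torus by a
finite group. Usually $X$ is singular, but it can be a topological
manifold even when the action is far from free. For instance
$(\Sph^1)^2/\pm1$ is a $2$-sphere, and its symmetric products are
complex projective spaces. Whether $X$ is a manifold is a local
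question, which was settled by Mikha\^{\i}lova \cite{Mi} and Lange
\cite{La1,La2}. The subject of this paper is the global problem of
deciding \textsl{which} manifolds are obtained.

In dimension three the answer can be taken from Dunbar's tables
\cite{Du}. The holomorphic version of the problem was solved by Hwang
and Mok \cite{HM} and by Demailly, Hwang and Peternell \cite{DHP}: a
compact complex manifold dominated by a complex torus is finitely
covered by a product of a torus and projective spaces. The real version
arises in quasiregular dynamics, as the Latt\`es case of the generalized
Lichnerowicz problem \cite[Section 11.6]{Ma}; examples and obstructions
can be found in \cite{AKP,Kan}. It is answered by the following theorem.

\begin{theorem}\label{main}
If $\R^n/\Gamma$ is a topological manifold, then it has a finite cover
homeomorphic to a product
\begin{equation}\label{list}
(\Sph^1)^d\times \Sph^{a_1}\times\cdots\times\Sph^{a_p}\times
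\C P^{b_1}\times\cdots\times\C P^{b_q},
\end{equation}
where $d,p,q\ge0$ and $a_i,b_j\ge2$. Every such product is the orbit
space of a crystallographic group. In particular, a closed simply
connected manifold is such an orbit space if and only if it is
homeomorphic to a product of spheres and complex projective spaces.
\end{theorem}

Call an isometry a \textsl{rotation} if its fixed set has codimension
two; its \textsl{plane} is the linear subspace orthogonal to the fixed
set. In the simply connected case these planes determine the factors.

\begin{theorem}\label{factors}
Suppose that $\R^n/\Gamma$ is a simply connected manifold. Let
$\h\subset\so(n)$ be the Lie algebra generated by the algebras
$\so(\Pi)$, where $\Pi$ runs over the planes of the rotations in
$\Gamma$. Then there is an orthogonal decomposition
$\R^n=\bigoplus V_i$ with $\Gamma=\prod\Gamma_i$ and
$\h=\bigoplus\h_i$, such that for each $i$ either
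\begin{enumerate}
\item $\h_i=\so(V_i)$ and $V_i/\Gamma_i$ is homeomorphic to a sphere, or
\item $\h_i=\uu(V_i)$ for some complex structure on $V_i$, and
$V_i/\Gamma_i$ is homeomorphic to a complex projective space.
\end{enumerate}
\end{theorem}

The real cohomology of $\R^n/\Gamma$ is an algebra of invariant forms
and is easy to compute. The difficulty lies in the torsion and in the
homeomorphism type. For example, real cohomology does not distinguish
$\Sph^5$ from $SU(3)/SO(3)$, which is excluded by Theorem \ref{main}.
The proof uses only the fact that the flat metric has cone angles at
most $2\pi$, and so it gives a more general result.

\begin{theorem}\label{polyhedral}
Every closed polyhedral manifold of nonnegative curvature has a finite
cover homeomorphic to a product of the form \eqref{list}.
\end{theorem}

Cheeger \cite{Ch} proved that harmonic forms on such a manifold are
parallel, and dimension four was studied by Panov \cite{Pa} and
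Orshanskiy \cite{Or}. The closest work concerns Petrunin's conjecture
\cite{Pe} that nonnegatively curved polyhedral spaces can be smoothed.
It was proved in dimension three in \cite{LMPS}. According to
\cite{FLS}, it has recently been proved in all dimensions by Bamler and
Cabezas-Rivas \cite{BC}, and a proof for manifolds was also announced by
Lavoyer, Lee and Schulze. These two proofs were not available when this
paper was written and are not used. The weak form of the conjecture that
is needed here, Theorem \ref{smoothing}, is proved directly, and no
priority is claimed for its statement. The construction rests on an
exact formula for the curvature of a cap whose width varies along a
face. The three classification theorems above appear to be new.

\medskip

A Latt\`es map of a closed manifold $M$ is a uniformly quasiregular map
covered by a similarity of $\R^n$ under a quasiregular map $\R^n\to M$
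whose fibers are the orbits of a discrete group of isometries. It is
called \textsl{chaotic} if the group is cocompact and the similarity is
expanding (see \cite{LZ}).

\begin{corollary}\label{lattes}
A closed manifold with a chaotic Latt\`es map has a finite cover
homeomorphic to a product of the form \eqref{list}.
\end{corollary}

Finally, the base of the torus fibration of a maximally degenerating
simply connected Calabi--Yau manifold is predicted to be a sphere
\cite{KS}, and a complex projective space in the hyperk\"ahler case (see
\cite{KLSV}). The second prediction was verified for Hilbert schemes and
generalized Kummer varieties in \cite{BM}. For a lattice $\Lambda$ of
rank $n$, a finite group $G\subset SL(\Lambda)$ and an elliptic curve
$E$, the natural torus fibration of $(E\otimes\Lambda)/G$ has base
$(\Sph^1\otimes\Lambda)/G$. Both predictions hold for these bases.

\begin{corollary}\label{kummer}
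Suppose that each singularity $\C^n/G_x$ of $(E\otimes\Lambda)/G$ has a
projective crepant resolution, and that $(E\otimes\Lambda)/G$ has a
simply connected projective resolution $Y$. Then
$(\Sph^1\otimes\Lambda)/G$ is homeomorphic to a product of spheres and
complex projective spaces. It is a sphere if $h^{p,0}(Y)=0$ for
$0<p<n$, and it is $\C P^{n/2}$ if $Y$ is irreducible holomorphic
symplectic.
\end{corollary}

\section{Flat orbifolds as polyhedral manifolds}

In this section Theorem \ref{main} is reduced to Theorem
\ref{polyhedral}, and the products \eqref{list} are realized as orbit
spaces.

\begin{definition}
A \textsl{closed polyhedral manifold} is a finite connected simplicial
complex $P$ which is a PL $n$-manifold without boundary, together with a
length metric for which every simplex is Euclidean. It has
\textsl{nonnegative curvature} if the total angle around every simplex
of codimension two is at most $2\pi$.
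\end{definition}

The following result is \cite[Theorem A]{La2} together with the main
theorem of \cite{La1}.

\begin{theorem}[Lange]\label{lange}
Let $G\subset O(n)$ be finite. If $\R^n/G$ is a topological manifold
without boundary, then $G=G_0\times I_1\times\cdots\times I_l$, where
the factors act in pairwise orthogonal subspaces, $G_0$ is generated by
rotations, and each $I_j$ is the binary icosahedral subgroup of $SU(2)$
acting on $\R^4$. If $G$ is generated by rotations, then $\R^n/G$ is a
PL manifold without boundary.
\end{theorem}

\begin{proposition}\label{local}
The space $\R^n/\Gamma$ is a topological manifold if and only if every
stabilizer $\Gamma_x$ is generated by rotations. In this case it is a
closed polyhedral manifold of nonnegative curvature.
\end{proposition}

\begin{proof}
The local models of $\R^n/\Gamma$ are the spaces $\R^n/\Gamma_x$. The
linear parts of elements of $\Gamma$ preserve a lattice and so have
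integer trace. A factor $I_j$ would contain an element of trace
$n-4+4\cos(2\pi/5)$, so no such factor occurs, and the first claim
follows from Theorem \ref{lange}. A sufficiently fine invariant
subdivision of a Dirichlet tiling gives a triangulation of
$\R^n/\Gamma$ by Euclidean simplices. It is a PL manifold by Theorem
\ref{lange}, and its angles in codimension two have the form $2\pi/m$.
\end{proof}

\begin{proposition}\label{realization}
Every product \eqref{list} is the orbit space of a crystallographic
group.
\end{proposition}

\begin{proof}
It is enough to express each factor as a finite isometric quotient of a
flat torus. The quotient of $(\Sph^1)^a$ by the group that conjugates an
even number of coordinates is the double of a cube, hence $\Sph^a$. The
quotient of $((\Sph^1)^2)^b$ by $(\Z/2)^b\rtimes\Sigma_b$ is the
symmetric product
\[
SP^b((\Sph^1)^2/\pm1)\cong SP^b(\Sph^2)\cong\C P^b.
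\]
This is the description of the space of commuting pairs in $Sp(b)$
modulo conjugation given in \cite[Section 6]{ACG}.
\end{proof}

\section{Caps of variable width}

In this section a model is constructed which replaces the tip of a cone
by a smooth cap, at a scale that depends on a Euclidean parameter.

\medskip

Curvature tensors are regarded as quadratic forms on bivectors. For
symmetric forms $A$ and $B$, let $A\wedge B$ be half of their
Kulkarni--Nomizu product, so that the unit sphere has $\Rm=g\wedge g$.
The inequality $\Rm\ge c$ means $\Rm\ge c\,g\wedge g$. If $A,B\ge0$ then
$A\wedge B\ge0$, as is seen by writing $A$ and $B$ as sums of squares.
A warped product $g_0+f^2h$ over a flat base, of any signature, has
curvature
\begin{equation}\label{warped}
f^2\left(\Rm_h-|\nabla f|^2\,h\wedge h\right)-2f\,\nabla^2f\wedge h.
\end{equation}

The caps are obtained from expanding Ricci solitons, following the use
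of these in \cite{SS,GS}. The existence part of
\cite[Theorem 1.3]{De} is needed.

\begin{theorem}[Deruelle]\label{deruelle}
Let $(Y,h)$ be a closed simply connected manifold of dimension at least
two with $\Rm_h\ge1$. There is a complete manifold $(E,g_E)$ with
$\Rm\ge0$ and a function $v$ with $\nabla^2v=\Ric+\frac12g_E$, such that
the complement of a compact set in $E$ is identified with
$(R,\infty)\times Y$, where $v=r^2/4$ and
\[
r^j\,|\nabla^j(g_E-dr^2-r^2h)|\to0\quad\text{as }r\to\infty,
\text{ for all }j\ge0.
\]
\end{theorem}

\begin{lemma}\label{cap}
Let $(Y,h)$ be a circle of length less than $2\pi$, or a closed simply
connected manifold of dimension at least two with $\Rm_h>1$. For every
$\eta>0$ there are a Riemannian manifold $(F,g_F)$, a smooth function
$\psi$ on $F$ and constants $S,c>0$ with the following properties, where
$\beta=g_F-\nabla^2\psi$ and $u=2\psi-|\nabla\psi|^2$.
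\begin{enumerate}
\item $F$ is the union of a closed disc $F_0$ and an end
$[S,\infty)\times Y$, on which $g_F=ds^2+s^2h$ and $\psi=s^2/2$.
\item $u\ge0$ on $F$, and $|\nabla\psi|^2\le2\psi\le S^2$ on $F_0$.
\item $\beta\ge-\eta\, g_F$.
\item $\Rm_F\ge c'\beta\wedge\beta$ for all $0\le c'\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b>1$ with $\Rm_h>b^2$, and let $(E,g_E,v)$ be given by Theorem
\ref{deruelle} for $b^2h$. If $Y$ is a circle, choose $b$ so that $b^2h$
has length $2\pi$, and take the flat plane with $v=r^2/4$. Put
$g_t=tg_E$ and $v_t=2tv$, so that $\nabla^2v_t\ge g_t$. After rescaling
$r$ by $\sqrt t$, the metrics $g_t$ converge smoothly to $dr^2+b^2r^2h$
on $1\le r\le3$ as $t\to0$, and $v_t=r^2/2$ there. The set
$\{v_t\le9/2\}$ is a closed disc, as $v_t$ is proper and strictly convex.

For $a>0$ the Gauss equation for the graph of $av_t$ shows that
$g_t+a^2dv_t^2$ has curvature
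\[
\Rm_{g_t}+\frac{a^2\,\nabla^2v_t\wedge\nabla^2v_t}
{1+a^2|\nabla v_t|^2}>0.
\]
On $1\le r\le3$ these metrics converge to $(1+a^2r^2)dr^2+b^2r^2h$, which
has $\Rm>0$ for the same reason. For small $t$ a cutoff therefore gives
a metric with $\Rm>0$ on the disc which equals this limit on
$2\le r\le3$. In terms of arc length $l$ it has the form $dl^2+f(l)^2h$
near the boundary, with $f''<0$, and $1<f'<b$ if $a$ is small. Normalize
so that the boundary is $l=0$ and $f(0)=1$.

Put $s_1=2+2/\eta$. Since $\int ds/s$ diverges, there is a smooth
function $\chi$ with $\chi=0$ for $s\le s_1$, with $\chi=1$ for
$s\ge s_2$, for some $s_2$, and with $0\le s\chi'\le\eta$. Extend $f$
smoothly to $[0,\infty)$ so that
\[
f''<0\text{ on }[0,s_2),\qquad f'=1\text{ on }[s_2,\infty),\qquad
I:=\int_0^\infty(f'-1)\,dl\le1.
\]
This defines $F$. Let $s=l+1+I$ and $S=s_2+1+I$. Then $f=s$ for
$s\ge S$. Moreover $f\ge s-1$, and by concavity
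$f'\le1+1/l\le(s-1)/(s-2)$ for $s>2$. Define
\[
\psi=\frac{s^2}2+\int_s^\infty t(1-\chi(t))\,dt.
\]
Then $\psi'=s\chi$, so $\psi$ is constant for $s\le s_1$, and it is
extended over the disc by this constant. Properties (1) and (2) are
clear. Where $\psi$ is not constant, the eigenvalues of $\nabla^2\psi$
are $\chi+s\chi'\le1+\eta$ and $\chi sf'/f\le s/(s-2)\le1+\eta$. This
proves (3).

By \eqref{warped}, outside the original disc the curvature operator has
a radial block $-f''/f\ge0$ and an angular block
$(\Rm_h-f'^2)/f^2>0$. Hence $\Rm_F>0$ on the compact set $s\le s_2$. For
$s\ge s_2$ the form $\beta$ is a multiple of $h$, so that
$\beta\wedge\beta$ involves only the angular block, and $\beta=0$ for
$s\ge S$. Property (4) follows by compactness.
\end{proof}

Now let $B$ be an open subset of a Euclidean space with metric $g_B$,
and let $\lambda$ be a positive smooth function on $B$. On $B\times F$
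consider the form
\begin{equation}\label{model}
g=g_B+\lambda^2g_F+d\lambda\otimes d(\lambda\psi)
+d(\lambda\psi)\otimes d\lambda .
\end{equation}
For vectors $X$ tangent to $B$ and $Z$ tangent to $F$,
\begin{equation}\label{norm}
g(X+Z,X+Z)=|X|^2+u\,d\lambda(X)^2
+|\lambda Z+d\lambda(X)\nabla\psi|_{g_F}^2,
\end{equation}
so $g$ is a Riemannian metric. On the end $s\ge S$, the substitution
$r=\lambda s$ turns it into the product metric $g_B+dr^2+r^2h$.

\begin{proposition}\label{formula}
With $D=1+u|\nabla\lambda|^2$, the curvature of \eqref{model} is
\[
\Rm_g=\lambda^2\Rm_F+\frac1D\Bigl(u\,\nabla^2\lambda\wedge\nabla^2\lambda
-2\lambda\,\nabla^2\lambda\wedge\beta
-\lambda^2|\nabla\lambda|^2\,\beta\wedge\beta\Bigr).
\]
If $\lambda$ is concave and $|\nabla\lambda|^2\le\min(c,S^{-2})$, then
$\Rm_g\ge-4\eta\,|\nabla^2\lambda|/\lambda$.
\end{proposition}

\begin{proof}
Give $B\times\R_{>0}\times\R\times F$, with coordinates $(x,l,w,z)$, the
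Lorentzian metric
\[
g_B+dl\otimes dw+dw\otimes dl+l^2g_F.
\]
The warping function $l$ is linear and has null gradient, so by
\eqref{warped} the curvature is $l^2\Rm_F$. The metric \eqref{model} is
the one induced on the common zero set of
\[
\varphi_1=\lambda(x)-l\qquad\text{and}\qquad\varphi_2=l\psi(z)-w.
\]
The formulas for Hessians in a warped product give $\Hess l=0$,
$\Hess w=lg_F$ and $\Hess(l\psi)=l\nabla^2\psi$. Therefore
$\Hess\varphi_1=\nabla^2\lambda$ and $\Hess\varphi_2=-l\beta$. The matrix
$Q_{ij}=\langle d\varphi_i,d\varphi_j\rangle$ and its inverse are
\[
Q=\begin{pmatrix}|\nabla\lambda|^2&1\\1&-u\end{pmatrix},\qquad
Q^{-1}=\frac1D\begin{pmatrix}u&1\\1&-|\nabla\lambda|^2\end{pmatrix}.
\]
By the Gauss equation
$\Rm_g=\lambda^2\Rm_F+\sum(Q^{-1})_{ij}\Hess\varphi_i\wedge\Hess\varphi_j$,
which is the stated formula.

Assume now the hypotheses on $\lambda$. On the end $u$ and $\beta$
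vanish, so $\Rm_g\ge0$ there. On $B\times F_0$ the first and last terms
have nonnegative sum, by Lemma \ref{cap}(4) and because $D\ge1$. The
second term is nonnegative. Since $-\nabla^2\lambda\ge0$, Lemma
\ref{cap}(3) bounds the third term from below by
\[
-\frac{2\eta}{\lambda}\,(-\nabla^2\lambda)\wedge(\lambda^2g_F).
\]
As $|\nabla\psi||\nabla\lambda|\le1$ on $B\times F_0$, equation
\eqref{norm} gives $\lambda^2g_F\le2g$ and
$-\nabla^2\lambda\le|\nabla^2\lambda|\,g$. The estimate follows.
\end{proof}

\section{Smoothing polyhedral manifolds}

In this section the singularities of a closed polyhedral $n$-manifold
$P$ of nonnegative curvature are removed, one codimension at a time.
The widths of the caps are chosen to be concave, so that Proposition
\ref{formula} applies, and homogeneous near the smaller faces, so that
the metric remains conical there. The letter $C$ denotes constants that
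depend only on $P$.

\medskip

Let $\Sigma_k$ be the union of the simplices of codimension at least
$k$, so that $\Sigma_{n+1}$ is empty. For a vertex $v$ let
$\ell_v:P\to[0,1]$ be its barycentric coordinate. Let $\mu_k(q)$ be the
$(n-k+1)$-th largest of the numbers $\ell_v(q)$. Then $\mu_k$ vanishes
exactly on $\Sigma_{k+1}$, and $\mu_n\ge1/(n+1)$. Fix $L\ge1$ such that
in every simplex $|\nabla\ell_v|\le L$, and the distance from a point $q$
to the affine span of a face $\sigma$ is at most
$L\max_{v\notin\sigma}\ell_v(q)$.

For positive numbers $t_i$ define a regularized minimum by
\[
m(t_1,\dots,t_j)=\int\min_i(\zeta_it_i)\,d\nu(\zeta_1)\cdots d\nu(\zeta_j),
\]
where $\nu$ is a fixed smooth probability measure supported in
$[1/2,1]$. This function is smooth, concave and homogeneous of degree
one, and $\frac12\min t_i\le m\le\min t_i$. A variable that exceeds twice
the minimum can be omitted without changing the value. By homogeneity
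and compactness, $|\nabla m|$ and $m|\nabla^2m|$ are therefore bounded.
On the interior $\sigma^\circ$ of a simplex put
\[
\rho_\sigma=\frac{m(\ell_v:v\in\sigma)}{400L}.
\]
This function is concave, with $|\nabla\rho_\sigma|\le C$ and
$|\nabla^2\rho_\sigma|\le C/\rho_\sigma$.

Let $N_\sigma$ be the normal cone of $\sigma$, formed by the vectors $y$
that are orthogonal to $\sigma$ and point into a simplex containing
$\sigma$. It is the cone over the link of $\sigma$, which is a sphere.
Define the tube
\[
U_\sigma=\{x+y\mid x\in\sigma^\circ,\ y\in N_\sigma,\
|y|<4\rho_\sigma(x)\}.
\]
For $q=x+y\in U_\sigma$ and every vertex $v$,
\begin{equation}\label{gap}
|\ell_v(q)-\ell_v(x)|<\frac1{100}\min_{w\in\sigma}\ell_w(x).
\end{equation}
Thus $U_\sigma$ is an open subset both of $P$ and of
$\sigma^\circ\times N_\sigma$. At its points, the coordinates of the
vertices of $\sigma$ exceed $99$ times all the other coordinates.

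\begin{lemma}\label{tubes}
The tubes have the following properties.
\begin{enumerate}
\item If $U_\sigma$ meets $U_\tau$, then one of the two simplices is a
face of the other.
\item Let $\tau$ be a proper face of $\sigma$, and let
$K\subset N_\tau$ be the open cone of vectors pointing into
$\sigma^\circ$. There is a smooth function $\rho_{\sigma,\tau}$ on $K$,
homogeneous of degree one and at most $C|x''|$ at $x''$, such that
$U_\sigma\cap U_\tau$ consists of the points $x'+x''+y$ of $U_\tau$ with
\[
x'\in\tau^\circ,\quad x''\in K,\quad y\in N_\sigma,\quad
|y|<4\rho_{\sigma,\tau}(x'').
\]
At these points $\rho_\sigma(x'+x'')=\rho_{\sigma,\tau}(x'')$.
\item If $\sigma$ has codimension $k\ge2$, then $\mu_k\le C\rho_\sigma$
and $|y|\le L\mu_{k-1}$ on $U_\sigma$. Outside the sets
$\{|y|<\rho_\sigma/2\}$ for these $\sigma$, $\mu_k\le C\mu_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a common point, the vertices of each simplex are those with the
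largest coordinates. This gives (1).

For (2) put $\rho_{\sigma,\tau}=m(\ell_v:v\in\sigma\setminus\tau)/400L$.
These coordinates vanish on $\tau$, so they are linear functions of
$x''$. Let $q=x+y\in U_\tau$, where $x=x'+x''$, belong to either of the
two sets being compared, and let
$a=\min_{v\in\sigma\setminus\tau}\ell_v(x)$. Then $a>0$ and
$L|y|<a/100$. For $w\in\tau$ it follows that
$\ell_w(q)>99\cdot0.99\,a$, and so $\ell_w(x)>2a$. Hence
$x\in\sigma^\circ$, and the vertices of $\tau$ can be omitted from
$\rho_\sigma(x)$. This proves (2).

On $U_\sigma$, $\mu_k=\min_{v\in\sigma}\ell_v$ and
$\mu_{k-1}=\max_{v\notin\sigma}\ell_v$, so the first part of (3) follows
from \eqref{gap} and the choice of $L$. Finally suppose that
$\mu_{k-1}(q)<\mu_k(q)/3200L^2$. Let $\sigma$ be spanned by the $n-k+1$
vertices with the largest coordinates, and write $q=x+y$ with $x$ in the
affine span of $\sigma$ and $y$ orthogonal to it. Then
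$|y|<\mu_k(q)/3200L$, so $\ell_v(x)\ge\mu_k(q)/2$ for $v\in\sigma$.
Therefore $\rho_\sigma(x)\ge\mu_k(q)/1600L>2|y|$.
\end{proof}

\begin{definition}
A \textsl{cone structure} on a dilation invariant open subset of
$N_\sigma$ is a smooth structure on which the dilations act smoothly,
together with a Riemannian metric $\gamma$ that is homogeneous of degree
two and satisfies
\[
\gamma(\xi,\cdot)=d(r^2/2),\qquad \theta^{-1}|y|\le r\le\theta|y|
\]
for some $\theta<2$. Here $\xi$ generates the dilations and
$r=|\xi|_\gamma$.
\end{definition}

The first condition says that $\gamma=dr^2+r^2h$ for a metric $h$ on the
hypersurface $r=1$. The function $r$ need not coincide with $|y|$.

\begin{proposition}\label{induction}
For $1\le k\le n$ and $\delta>0$ there are a smooth structure and a
Riemannian metric $g_k$ on $P\setminus\Sigma_{k+1}$ such that:
\begin{enumerate}
\item if $\tau$ has codimension greater than $k$, then on
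$U_\tau\setminus\Sigma_{k+1}$ they are the product of the Euclidean
structure of $\tau^\circ$ with a cone structure on the corresponding part
of $N_\tau$;
\item $\Rm\ge-\delta/\mu_k^2$;
\item $\vol(g_k)\le\vol(P)+k$, and $g_k$ is the original flat metric
outside the tubes of the simplices of codimension at least two.
\end{enumerate}
\end{proposition}

\begin{proof}
For $k=1$ take the original metric. Let $k\ge2$ and $0<\eta<1/2$, and
let $g_{k-1}$ be given by induction with $\eta/4L^2$ in place of
$\delta$; for $k=2$ it is the original metric. The tubes of the simplices
$\sigma$ of codimension $k$ are disjoint. On each of them
\[
g_{k-1}=g_\sigma+dr^2+r^2h
\]
away from $\sigma^\circ$, where $(Y,h)$ is a closed manifold homeomorphic
to $\Sph^{k-1}$. If $k=2$, then $Y$ is a circle of length at most
$2\pi$. If $k\ge3$, then $r\le2L\mu_{k-1}$ and the curvature bound for
$g_{k-1}$ give $\Rm_h\ge1-\eta$. Write $\rho=\rho_\sigma$. The metric is
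modified in two steps inside the set $\{r\le\rho\}$, which lies in
$U_\sigma$ and is closed in $P\setminus\Sigma_{k+1}$.

The first step narrows the cone. Fix a smooth function $0\le\chi\le1$
equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$, and replace the
metric by
\[
g_\sigma+dr^2+f^2h,\qquad f=r\bigl(1-\eta\chi(r/\rho)\bigr).
\]
Where $\rho/2\le r\le\rho$, the bounds on the derivatives of $\rho$ give
$\bigl||\nabla f|^2-1\bigr|\le C\eta$ and $|\nabla^2f|\le C\eta/\rho$.
Hence $\Rm\ge-C\eta/\rho^2$ there, by \eqref{warped}. Where
$r\le\rho/2$, the metric is the product of $g_\sigma$ with the cone over
$h'=(1-\eta)^2h$. Either $h'$ has length less than $2\pi$, or
$\Rm_{h'}\ge1/(1-\eta)>1$. In both cases this product has $\Rm\ge0$.

The second step inserts a cap. Let $F$, $\psi$ and $S$ be given by Lemma
\ref{cap} for $(Y,h')$ and $\eta$. As $F_0$ is a disc with boundary $Y$,
there is a homeomorphism $\phi:F\to N_\sigma$ which identifies the end
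with $\{r\ge S\}$ in the obvious way. Put $\lambda=\varepsilon\rho$,
where $\varepsilon>0$ is chosen last and $\varepsilon S<1/2$. Identify
$\sigma^\circ\times F$ with $\sigma^\circ\times N_\sigma$ by
\[
(x,z)\mapsto(x,\lambda(x)\phi(z)).
\]
On $\{r<\rho/2\}$ use the smooth structure of $\sigma^\circ\times F$ and
the metric \eqref{model}. They agree with those of the first step
outside the core $\sigma^\circ\times F_0=\{r\le S\lambda\}$. For small
$\varepsilon$, Proposition \ref{formula} gives
\[
\Rm\ge-4\eta|\nabla^2\rho|/\rho\ge-C\eta/\rho^2 .
\]
The constant $C$ does not depend on $h$ or $F$.

This defines $g_k$. By Lemma \ref{tubes}(3) it satisfies
$\Rm\ge-C\eta/\mu_k^2$, both in the sets $\{r\le\rho\}$ and outside
them. Hence (2) holds for small $\eta$. The first step does not increase
volume, and the cores have volume $O(\varepsilon^k)$ by \eqref{norm}.
Hence (3) holds for small $\varepsilon$.

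It remains to prove (1). By Lemma \ref{tubes}(1), only the simplices
$\sigma$ containing $\tau$ affect $U_\tau$. By Lemma \ref{tubes}(2), the
function $\rho$ on $U_\sigma\cap U_\tau$ is independent of $x'$ and
homogeneous of degree one in $x''$. Comparing the two product
descriptions of $g_{k-1}$ shows that the old cone metric of $N_\tau$ is
$|dx''|^2+dr^2+r^2h$ in this region. Thus $g_k$ is the product of
$g_\tau$ with the metric $\gamma$ obtained by performing the same two
steps in $N_\tau$, with $K$ and $\rho_{\sigma,\tau}$ in place of
$\sigma^\circ$ and $\rho_\sigma$. This metric is homogeneous of degree
two. The first step does not change the form $\gamma(\xi,\cdot)$. In a
core the dilations act only on $x''$, and $\xi\lambda=\lambda$, so
\eqref{model} gives
\[
\gamma(\xi,\cdot)=d\left(\tfrac12|x''|^2+\lambda^2\psi\right),\qquad
\gamma(\xi,\xi)=|x''|^2+2\lambda^2\psi .
\]
The old value of $\gamma(\xi,\xi)$ was $|x''|^2+r^2$. In the core both
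$r^2$ and $2\lambda^2\psi$ are at most
$S^2\lambda^2\le CS^2\varepsilon^2|x''|^2$. The ratio of the two values
therefore tends uniformly to $1$ as $\varepsilon\to0$, and $\gamma$ is a
cone structure for small $\varepsilon$.
\end{proof}

A small ball around the barycenter of an $n$-simplex meets no tube of a
proper face. The case $k=n$ thus gives the following.

\begin{theorem}\label{smoothing}
Let $P$ be a closed polyhedral manifold of nonnegative curvature. There
are $r_0,V>0$ such that for every $\delta>0$ there is a smooth Riemannian
manifold $M_\delta$, homeomorphic to $P$, which has $\Rm\ge-\delta$, has
volume at most $V$, and contains a Euclidean ball of radius $r_0$.
\end{theorem}

\section{Nonnegative curvature and the classification}

In this section Theorems \ref{polyhedral} and \ref{main} are proved.
Two known results are recalled first. The first is the case of the
curvature operator in \cite[Corollary 4]{BCW}.

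\begin{theorem}[Bamler, Cabezas-Rivas, Wilking]\label{bcw}
Let $X$ be a Gromov--Hausdorff limit of closed $n$-manifolds with
diameter bounded above, volume bounded away from zero and
$\Rm\ge-\delta_i$, where $\delta_i\to0$. Then there is a closed manifold
$M$ homeomorphic to $X$ and a Ricci flow $g(t)$ on $M$, defined for small
$t>0$, which has $\Rm\ge0$ and converges to $X$ in the Gromov--Hausdorff
sense as $t\to0$.
\end{theorem}

The second combines \cite{CG} with the classification of manifolds with
nonnegative curvature operator, which was completed in \cite{BW}; see
\cite[Chapter 7]{CLN}.

\begin{theorem}\label{structure}
Let $M$ be a closed manifold with $\Rm\ge0$. Its universal cover is
isometric to $\R^d\times N$ with $N$ compact, and a finite cover of $M$
is diffeomorphic to $(\Sph^1)^d\times N$. Every irreducible de Rham
factor of $N$ is diffeomorphic to a sphere or a complex projective space,
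or is isometric to a symmetric space of compact type.
\end{theorem}

The Euclidean ball in Theorem \ref{smoothing} is used twice: to bound
the diameter, and to exclude symmetric factors.

\begin{proof}[Proof of Theorem \ref{polyhedral}]
Let $p$ be the center of the Euclidean ball in $M_\delta$. Suppose that
a point $q$ is at distance $R$ from $p$, where
$2r_0\le R\le\delta^{-1/2}$. The annulus around $q$ with radii $R\pm r_0$
contains the ball. As in the argument of Calabi and Yau, the
Bishop--Gromov inequality gives
\[
\omega_nr_0^n\le C(n)\,\frac{r_0}R\,V,
\]
where $\omega_n$ is the volume of the unit ball. Hence the diameters of
the $M_\delta$ are uniformly bounded for small $\delta$. A sequence of
them with $\delta\to0$ converges to a compact space $X$, which contains a
metric ball isometric to a Euclidean $n$-ball of radius $r_1=r_0/3$. By
Perelman's stability theorem \cite{Kap}, $X$ is homeomorphic to $P$. Let
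$(M,g(t))$ be given by Theorem \ref{bcw}. By Theorem \ref{structure} it
suffices to find a time at which the universal cover $\widetilde M$ has
no irreducible factor that is symmetric of compact type.

Suppose there is none, and take times $t_1>t_2>\cdots$ tending to zero.
At time $t_j$ there is such a factor. By uniqueness of complete Ricci
flows of bounded curvature \cite{CZ}, it remains a factor on
$[t_j,t_1]$ and shrinks homothetically. At time $t_1$ there are only
finitely many irreducible nonflat factors, so the same one, say
$(Z,g_Z)$ with $\Ric=\kappa g_Z$ and $\kappa>0$, occurs for infinitely
many $j$. Therefore
\[
(\widetilde M,g(t))=\bigl(Z,(1+2\kappa(t_1-t))\,g_Z\bigr)\times N_t
\qquad\text{for all }0<t\le t_1,
\]
where $N_t$ has $\Ric\ge0$.

By Bishop's inequality for $N_t$, the volume of a ball of radius $r_1$
in $(M,g(t))$ is at most that of a ball of the same radius in the
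product of the first factor with a Euclidean space. The first factor is
homogeneous, has positive Ricci curvature, and stays in a compact family
of metrics. Hence this volume is at most $(1-\varepsilon)\omega_nr_1^n$,
for some $\varepsilon>0$ independent of $t$ and of the center. By volume
convergence \cite[Theorem 5.9]{CC}, every ball of radius $r_1$ in $X$
satisfies the same bound. This contradicts the existence of the
Euclidean ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{polyhedral} with Propositions \ref{local} and
\ref{realization}. A simply connected manifold has no nontrivial
connected cover, and in that case $d=0$.
\end{proof}

\begin{remark}
It follows that a simply connected manifold of the form $\R^n/\Gamma$
has torsion free homology. In dimension five the only possibilities are
$\Sph^5$ and $\Sph^2\times\Sph^3$. No claim is made about which finite
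quotients of the products \eqref{list} occur.
\end{remark}

\section{Irreducible factors and torus quotients}

In this section the factors are identified in terms of the group, and
the two corollaries are derived. Identify $\so(V)$ with $\Lambda^2V$ by
$(a\wedge b)(v)=\langle a,v\rangle b-\langle b,v\rangle a$. A set of
planes is called \textsl{connected} if it cannot be divided into two
nonempty, mutually orthogonal subsets.

\begin{lemma}\label{lie}
Suppose that $V$ is spanned by a connected set of planes, and let $\h$
be the Lie algebra generated by their bivectors. Then $\h=\so(V)$, or
$\h=\uu(V)$ for an orthogonal complex structure on $V$.
\end{lemma}

\begin{proof}
Consider the subspaces $W$ that contain one of the planes and satisfy
either $\so(W)\subset\h$ with $\dim W\ge3$, or $\uu(W)\subset\h$ for some
orthogonal complex structure $J$ on $W$. Each of the planes is such a
subspace. It is enough to show that $W$ can be enlarged if $W\ne V$,
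because $\uu(V)$ is either equal to $\so(V)$ or maximal in it. By
connectedness some plane is neither contained in $W$ nor orthogonal to
it. Its bivector does not preserve $W$, so it has a nonzero component in
$W\wedge W^\perp$.

In the first case $\h$ contains $\Lambda^2W$, the action of $\so(W)$ on
$\Lambda^2W^\perp$ is trivial, and $W$ is absolutely irreducible. Hence
$\h$ contains $W\wedge e$ for some nonzero $e\in W^\perp$, and so it
contains $\so(W\oplus\R e)$.

In the second case $(\operatorname{ad}J)^2$ equals $-1$ on
$W\wedge W^\perp$, and has only the eigenvalues $0$ and $-4$ on
$\Lambda^2W\oplus\Lambda^2W^\perp$. Thus $\h$ contains an irreducible
$\uu(W)$-submodule of $W\wedge W^\perp$. It consists of the elements
\[
A_w=w\wedge e+Jw\wedge f,\qquad w\in W,
\]
for some $e,f\in W^\perp$. After replacing $w$ by a complex multiple it
can be assumed that $e\perp f$ and $|f|\le|e|=1$. If $|f|=1$, put $Je=f$;
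then $\h$ contains $\uu(W\oplus\R e\oplus\R f)$. If $|f|<1$, then for a
unit vector $w$
\[
[A_w,A_{Jw}]=(1+|f|^2)\,w\wedge Jw-2\,e\wedge f,
\]
so that $e\wedge f\in\h$, and
\[
[e\wedge f,A_w]+A_{Jw}=(1-|f|^2)\,Jw\wedge e .
\]
Hence $\h$ contains $W\wedge e$, and therefore $\so(W\oplus\R e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factors}]
Since $\R^n/\Gamma$ is simply connected, $\Gamma$ is generated by its
stabilizers \cite{Ar}. By Proposition \ref{local} it is generated by
rotations. Divide their planes into maximal connected sets, with spans
$V_i$, and let $\Gamma_i$ and $\h_i$ be generated by the corresponding
rotations and bivectors. The $V_i$ are mutually orthogonal and $\Gamma_i$
moves only the $V_i$ coordinate. Thus $\Gamma=\prod\Gamma_i$, and
$\R^n=\bigoplus V_i$ by cocompactness. Each $\Gamma_i$ is a
crystallographic group of $V_i$ whose stabilizers are generated by
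rotations. So $X_i=V_i/\Gamma_i$ is a simply connected manifold, and by
Theorem \ref{main} it is a product of spheres and complex projective
spaces.

The ring $H^*(X_i;\R)$ is the algebra of alternating forms on $V_i$ that
are invariant under the linear parts of $\Gamma_i$. A rotation with plane
$\Pi$ fixes no nonzero vector of $\Pi$. Its invariant forms are therefore
$(\Lambda^0\Pi\oplus\Lambda^2\Pi)\otimes\Lambda^*\Pi^\perp$, which are
also the invariant forms of $\so(\Pi)$. Hence
\[
H^*(X_i;\R)\cong(\Lambda^*V_i)^{\h_i}.
\]
By Lemma \ref{lie} this ring is generated by the volume form or by the
K\"ahler form. It follows that $X_i$ has only one factor, which is a
sphere in the first case and a complex projective space in the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lattes}]
A nonconstant quasiregular map is open. Hence the map $\R^n\to M$ induces
a continuous open injection of the compact space $\R^n/\Gamma$ into $M$.
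This is a homeomorphism, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kummer}]
Put $T=\Sph^1\otimes\Lambda$, so that $E\otimes\Lambda\cong T\times T$ as
a $G$-space. The stabilizer of $x\in T$ is that of $(x,0)$. By
Yamagishi's theorem \cite{Ya}, a finite subgroup of $SL_n(\C)$ whose
quotient has a projective crepant resolution is generated by elements of
age one. The age of an element of $SO(n)$ is half the codimension of its
fixed space. Thus $G_x$ is generated by rotations, and $T/G$ is a
manifold by Proposition \ref{local}.

Resolving quotient singularities does not change the fundamental group
\cite[Theorem 7.8]{Ko}. So $(E\otimes\Lambda)/G$ is simply connected, and
so is its retract $T/G$. By Theorem \ref{main}, $T/G$ is a product of
spheres and complex projective spaces. Finally, the holomorphic forms on
$Y$ are the $G$-invariant holomorphic forms on $E\otimes\Lambda$, and
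this algebra is isomorphic to $H^*(T/G;\C)$. In the two cases of the
statement it is generated by one form, of degree $n$ and of degree $2$
respectively.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} A. Adem, F. R. Cohen and J. M. G\'omez, \emph{Stable
splittings, spaces of representations and almost commuting elements in
Lie groups}, Math. Proc. Cambridge Philos. Soc. 149 (2010).

\bibitem{Ar} M. A. Armstrong, \emph{The fundamental group of the orbit
space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).

\bibitem{AKP} L. Astola, R. Kangaslampi and K. Peltonen,
\emph{Latt\`es-type mappings on compact manifolds}, Conform. Geom. Dyn.
14 (2010).

\bibitem{BC} R. H. Bamler and E. Cabezas-Rivas, \emph{Smoothing
polyhedral spaces via Ricci flow} (2026), as cited in \cite{FLS}.

\bibitem{BCW} R. H. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The
Ricci flow under almost non-negative curvature conditions}, Invent. Math.
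217 (2019); arXiv:1707.03002.

\bibitem{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive
curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem{BM} M. Brown and E. Mazzon, \emph{The essential skeleton of a
product of degenerations}, Compos. Math. 155 (2019).

\bibitem{Ch} J. Cheeger, \emph{A vanishing theorem for piecewise constant
curvature spaces}, Lecture Notes in Math. 1201, Springer, 1986.

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of
spaces with Ricci curvature bounded below I}, J. Differential Geom. 46
(1997).

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of
complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow
on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{CLN} B. Chow, P. Lu and L. Ni, \emph{Hamilton's Ricci flow},
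Amer. Math. Soc., 2006.

\bibitem{DHP} J.-P. Demailly, J.-M. Hwang and T. Peternell, \emph{Compact
manifolds covered by a torus}, J. Geom. Anal. 18 (2008).

\bibitem{De} A. Deruelle, \emph{Smoothing out positively curved metric
cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem{Du} W. D. Dunbar, \emph{Geometric orbifolds}, Rev. Mat. Univ.
Complut. Madrid 1 (1988).

\bibitem{FLS} L. Flower, M.-C. Lee and F. Schulze, \emph{Uniqueness of
Ricci flows from singular initial data}, arXiv:2611.06814.

\bibitem{GS} P. Gianniotis and F. Schulze, \emph{Ricci flow from spaces
with isolated conical singularities}, Geom. Topol. 22 (2018).

\bibitem{HM} J.-M. Hwang and N. Mok, \emph{Projective manifolds dominated
by abelian varieties}, Math. Z. 238 (2001).

\bibitem{Kan} I. Kangasniemi, \emph{Obstructions for automorphic
quasiregular maps and Latt\`es-type uniformly quasiregular maps},
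arXiv:1902.04460.

\bibitem{Kap} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys
in Differential Geometry XI, International Press, 2007.

\bibitem{Ko} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of
algebraic varieties}, Invent. Math. 113 (1993).

\bibitem{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a and C. Voisin,
\emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst.
Fourier 68 (2018).

\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Homological mirror
symmetry and torus fibrations}, in Symplectic geometry and mirror
symmetry, World Scientific, 2001.

\bibitem{La1} C. Lange, \emph{Characterization of finite groups generated
by reflections and rotations}, J. Topol. 9 (2016).

\bibitem{La2} C. Lange, \emph{When is the underlying space of an orbifold
a manifold?}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{LMPS} N. Lebedeva, V. Matveev, A. Petrunin and V. Shevchishin,
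\emph{Smoothing 3-dimensional polyhedral spaces}, arXiv:1411.0307.

\bibitem{LZ} Z. Li and H. Zheng, \emph{A class of Latt\`es maps with
cellular structures}, arXiv:2512.00372.

\bibitem{Ma} G. J. Martin, \emph{The theory of quasiconformal mappings in
higher dimensions I}, arXiv:1311.0899.

\bibitem{Mi} M. A. Mikha\^{\i}lova, \emph{On the quotient space modulo
the action of a finite group generated by pseudoreflections}, Izv. Akad.
Nauk SSSR Ser. Mat. 48 (1984).

\bibitem{Or} S. Orshanskiy, \emph{A PL-manifold of nonnegative curvature
homeomorphic to $S^2\times S^2$ is a direct metric product},
arXiv:0807.1922.

\bibitem{Pa} D. Panov, \emph{Polyhedral K\"ahler manifolds}, Geom. Topol.
13 (2009).

\bibitem{Pe} A. Petrunin, \emph{Polyhedral approximations of Riemannian
manifolds}, Turkish J. Math. 27 (2003).

\bibitem{SS} F. Schulze and M. Simon, \emph{Expanding solitons with
non-negative curvature operator coming out of cones}, Math. Z. 275
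(2013).

\bibitem{Ya} R. Yamagishi, \emph{On smoothness of minimal models of
quotient singularities by finite subgroups of $SL_n(\C)$}, Glasg. Math.
J. 60 (2018).

\end{thebibliography}

\end{document}
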